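# The parity of the partition function and the Igusa tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partition function $p(n)$ takes each parity $\gg X^{4/5}/\log X$ times for $n\le X$, and that it does so in every arithmetic progression. The best previous exponent was $3/4$, and in a general progression it was $1/2$. The same bound holds, modulo any prime, for the nonzero coefficients of integral weight modular forms of level prime to the modulus that retain a pole at a cusp. The proof splits a Hecke translate of the form into many conjugate functions on an Igusa curve, of which only boundedly many inherit the pole.

## 1. Introduction

Modulo 2, the discriminant form is $\Delta=\sum_{s>0\text{ odd}}q^{s^2}$. Nicolas and Serre [NS] determined the Hecke algebra acting on polynomials in $\Delta$. Monsky [M] did the same in levels 3 and 5. In level 3 he works with the positive powers of $D=\sum_{s>0,\,(s,6)=1}x^{s^2}$. A principal application of this theory [BN] concerns the reciprocal
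$$1/D=\sum_{n\ge0}p(n)x^{24n-1}\quad\text{in }\mathbb F_2((x)).$$

Let $N_{\rm even}(X)$ and $N_{\rm odd}(X)$ count the $n\le X$ with $p(n)$ even and odd. Parkin and Shanks [PS] conjectured that both are asymptotic to $X/2$.

### Previous results

Nicolas, Ruzsa and Sárközy [NRS] proved in 1998 that both counts are at least $X^{1/2-o(1)}$. This was refined to

- $N_{\rm even}(X)\gg\sqrt X\log\log X$ by Bellaïche and Nicolas [BN];
- $N_{\rm odd}(X)\gg\sqrt X/\log\log X$ by Bellaïche, Green and Soundararajan [BGS];
- $N_{\rm odd}(X)\gg\sqrt X$ by Zheng, building on work of Ono and Swaminathan (see [W, §1]).

In November 2026, Wang [W] broke the square-root barrier by proving
$$\min\{N_{\rm even}(X),N_{\rm odd}(X)\}\gg \frac{X^{3/4}}{\log X\log\log X}.$$

Ono [O] and Radu [R2] proved Subbarao's conjecture that both parities occur infinitely often in every arithmetic progression. To my knowledge, the best exponent for a general progression has remained $1/2$ [A, BGS].

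### New results

**Theorem 1.** *Fix integers $t\ge1$ and $r$, and $i\in\{0,1\}$. For all large $X$,*
$$\#\{n\le X:\ n\equiv r \bmod t,\ \ p(n)\equiv i \bmod 2\}\ \gg_t\ \frac{X^{4/5}}{\log X}.$$

The method works in every characteristic. Fix a prime $\ell$ and a prime $\lambda$ of $\overline{\mathbb Q}$ above it. Call a modular form *$\lambda$-integral* if its coefficients at $\infty$ are $\lambda$-integral elements of some number field.

**Theorem 2.** *Let $\ell\nmid N$, and let $f=\sum a(n)q^n$ be a $\lambda$-integral weakly holomorphic form of integral weight on $\Gamma_1(N)$. Suppose that its principal part at some cusp is nonzero modulo $\lambda$. Then for every $c\in\overline{\mathbb F}_\ell$ and all large $X$,*
$$\#\{1\le n\le X:\ a(n)\bmod\lambda\ne c\}\ \gg_{f,\lambda}\ \frac{X^{4/5}}{\log X}.$$

This applies to Klein's $j$ modulo every prime. In [BGS] it is noted that no lower bound was available for $j$ modulo $3,5,7$ or $11$.

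For weakly holomorphic forms of half-integral weight, the main theorem of [BGS] gives $\gg\sqrt X/\log\log X$ nonzero coefficients. We obtain the sharp bound, which is attained by theta series.

**Theorem 3.** *A nonconstant series in $\overline{\mathbb F}_\ell((q))$ that is algebraic over $\overline{\mathbb F}_\ell(j)$ has $\gg\sqrt X$ nonzero coefficients up to $q^X$. This includes every nonconstant reduction of a $\lambda$-integral weakly holomorphic form of half-integral weight on any $\Gamma_1(4N)$. In particular, $3\nmid p(n)$ for $\gg\sqrt X$ values of $n\le X$.*

Finally, a different argument goes beyond $4/5$ along a sequence of scales.

**Theorem 4.** $\displaystyle\limsup_{X\to\infty}\frac{\log N_{\rm odd}(X)}{\log X}\ge\frac{1+\sqrt5}{4}=0.809\ldots$

These results do not give positive density, which remains open.

### The idea

The series $1/D$ is the reduction of $j^{1/3}$, with $x=q^{1/3}$. For a prime $m$, the Hecke translate $T_mj^{1/3}$ has a pole of order $m$ in $x$, but its principal part is a single monomial.

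Split this translate according to its exponents modulo $Q=2^a$. Modulo 2, the $Q/8$ nonzero pieces are conjugate algebraic functions. Their product has only $O(Q^3)$ poles away from the cusp, uniformly in $m$, and only one piece has a pole at the cusp. So the orders of vanishing of the other pieces add up to $O(Q^3+m)$.

Thus, even for $m$ of size $Q^3$, most pieces begin at an exponent $O(Q^2)$. Each such prime $m$ then supplies $\gg Q$ odd partition values of index $O(Q^5)$.

Hecke translates of $j^{1/3}$ are also the starting point of [W], where they are multiplied by theta series. Restriction to progressions, products over square classes of progressions, and expansions at other cusps appear in [O, R1, R2]. The new ingredient here is the uniform estimate of Proposition 3.2.

## 2. Dissection of algebraic $q$-series

Let $k=\overline{\mathbb F}_\ell$ and $\mathbb K=\bigcup_{\ell\nmid N}k((q^{1/N}))$. Write $\operatorname{ord}$ for the $q$-adic order and $y^+=\max(y,0)$.

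The letter $Q$ always denotes a power of $\ell$. Exponents of elements of $\mathbb K$ lie in $\mathbb Z_{(\ell)}$, so they can be reduced modulo $Q$. For $b\in\mathbb Z/Q$ put
$$P_b\Big(\sum a(e)q^e\Big)=\sum_{e\equiv b\ (Q)}a(e)q^e .$$
We write $P_{b,Q}$ when the modulus needs to be shown.

Let $j\in\mathbb K$ be the reduction of the $j$-function. A *curve field* is a finite extension of $k(j)$ inside $\mathbb K$. It is separable over $k(j)$, because $j$ is not an $\ell$-th power in $\mathbb K$. We identify its places with normalized valuations $v$. The degree of a function is the degree of its polar divisor, and $L^Q$ denotes the field of $Q$-th powers of a field $L$.

**Lemma 2.1.** *Let $Q>1$. Let $L$ be a curve field containing a series $\theta\neq0$ whose exponents are all $\equiv1 \bmod Q$. Put $\omega=d\theta/\theta$.*

1. *We have $L=\bigoplus_{b \bmod Q}\theta^bL^Q$, and $P_b$ is the projection onto $\theta^bL^Q$.*
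2. *If $\sigma$ is an automorphism of $L$ and all exponents of $\sigma\theta$ are congruent to a unit $u$ modulo $Q$, then $\sigma P_b=P_{ub}\,\sigma$.*
3. *For every place $v$ and every $\varphi\in L$,*
$$v(P_b\varphi)\ge v(\varphi)-(Q-1)(1+v(\omega)).$$

*Proof.* Elements of $\theta^bL^Q$ have all exponents $\equiv b \bmod Q$, so the sum in (1) is direct. It equals $L$ because $[L:L^Q]=Q$.

In (2), part (1) gives $\sigma\theta\in\theta^uL^Q$. So $\sigma$ maps the $b$-th summand onto the $ub$-th.

For (3), note that $\theta$ is not an $\ell$-th power, so $\omega\ne0$. Put $\partial\psi=d\psi/\omega$ and $\epsilon_v=1+v(\omega)\ge0$. Then $v(\partial\psi)\ge v(\psi)-\epsilon_v$. Since $\partial$ acts on $\theta^iL^\ell$ as multiplication by $i$, we have $P_{0,\ell}=1-\partial^{\ell-1}$.

Represent $b$ by an integer and let $\ell Q'\mid Q$. If $P_{b,Q'}\varphi=\theta^b\psi^{Q'}$, then
$$P_{b,\ell Q'}\varphi=\theta^b\big((1-\partial^{\ell-1})\psi\big)^{Q'}.$$
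This step lowers the valuation by at most $Q'(\ell-1)\epsilon_v$. Summing over $Q'=1,\ell,\dots,Q/\ell$ proves (3). ∎

Let $\Sigma_0$ be the subset of the $j$-line consisting of $\infty$ and the supersingular points.

**Proposition 2.2.** *For each $Q\ge8$ there are a curve field $K_Q$, Galois over $k(j)$, an element $\theta\in K_Q^\times$, and a homomorphism $\chi:\operatorname{Gal}(K_Q/k(j))\to(\mathbb Z/Q)^\times$ such that:*

- **(a)** *for every $\sigma$, all exponents of $\sigma\theta$ are $\equiv\chi(\sigma)\bmod Q$;*
- **(b)** *the image of $\chi$ is the group of squares;*
- **(c)** *$[K_Q:k(j)]\ll_\ell Q$ and $\operatorname{genus}(K_Q)\ll_\ell Q^2$;*
- **(d)** *$Q\mid v(\theta)$ for every place $v$ not above $\Sigma_0$.*

These are standard properties of the Igusa tower. For $\ell=2$ we give a direct construction, and for that prime $K_Q$ always means the field constructed here.

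*Proof for $\ell=2$.* Here $j=1/\Delta$ and $\Sigma_0=\{0,\infty\}$. Put $M=Q/2$. For odd $a$ let
$$\theta_{a,M}=\sum_{s\in\mathbb Z,\ s\equiv a\ (M)}q^{s^2}=P_{a^2,Q}\,\Delta .$$
Thus $\theta_{a,4}=\Delta$. We claim that
$$\theta_{a,2M}+\theta_{a+M,2M}=\theta_{a,M},\qquad \theta_{a,2M}\,\theta_{a+M,2M}=\Delta^{M^2/2}\,\theta_{a+M/2,M}^2. \tag{2.1}$$

The first identity is clear. For the second, write the two summation variables as $y-y'$ and $y+y'$, so that the exponent is $2y^2+2y'^2$. Then $y\equiv a+M/2\bmod M$ and $y'\equiv y-a \bmod 2M$. For each such $y$, and each positive odd multiple $n$ of $M/2$, exactly one of $y'=\pm n$ is allowed. This proves (2.1).

*Poles.* By (2.1) and induction, each $\theta_{a,M}$ is integral over $k[\Delta]$ and has no zeros or poles outside $\Sigma_0$. At a pole $v$ of $\Delta$ we also have
$$-v(\theta_{a,M})\le \frac{M^2}{12}\,|v(\Delta)|. \tag{2.2}$$
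Indeed, this holds for $M=4$. The quadratic equation given by (2.1) then bounds the next constant by $M^2/4+M^2/12=(2M)^2/12$.

Set $\theta=\theta_{1,M}$ and $K_Q=k(\Delta,\theta)$. Property (d) holds. By Lemma 2.1(1), $K_Q$ contains every $\theta_{a,M}$, so $K_Q\subset K_{2Q}$.

*The Galois action.* We show by induction that $K_Q/k(\Delta)$ is Galois, and that each automorphism acts by $\theta_{a,M}\mapsto\theta_{ua,M}$ for some odd $u$. This is trivial for $Q=8$.

Let $\sigma$ be a $k(\Delta)$-embedding of $K_{2Q}$ in an algebraic closure of $\mathbb K$, acting on $K_Q$ through $u$. By (2.1), $\sigma\theta_{1,2M}=\theta_{u',2M}$ with $u'\in\{u,u+M\}$. So $\sigma$ preserves $K_{2Q}$. Lemma 2.1(2) then gives $\sigma\theta_{a,2M}=\theta_{u'a,2M}$ for all $a$, completing the induction.

Thus $\chi(\sigma)=u^2 \bmod Q$ is an injective homomorphism satisfying (a).

The element $U=\theta_{1,8}/\Delta$ satisfies $U^2+U=\Delta^8$. Hence $V=U+\Delta^4+\Delta^2+\Delta$ satisfies $V^2+V=\Delta$. This has no solution in $k(\Delta)$, so $K_{16}\ne k(\Delta)$.

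For $Q\geq16$, the image of $\chi$ therefore contains an element $\equiv9\bmod16$. Such an element generates the squares modulo $Q$. This proves (b), and shows that $K_Q/k(\Delta)$ is cyclic of degree $M/4$.

*The genus.* The element $U=\theta_{1,2M}/\theta_{1,M}$ generates $K_{2Q}$ over $K_Q$, and
$$U^2+U=A:=\Delta^{M^2/2}\,(\theta_{1+M/2,M}/\theta_{1,M})^2 .$$
On $K_Q$ we have $\deg\Delta=M/4$, and $\deg\theta_{a,M}\le M^3/48$ by (2.2). So $\deg A\le M^3/4$.

All exponents of $U$ and $A$ are divisible by $Q$. By Lemma 2.1(1), $U=W^Q$ and $A=B^Q$ with $W\in K_{2Q}$ and $B\in K_Q$. Then $K_{2Q}=K_Q(W)$, where $W^2+W=B$ and $\deg B\le M^2/8$.

The different of this Artin–Schreier extension has degree at most $2\deg B$ [S, Prop. 3.7.8]. Writing $g_Q$ for the genus of $K_Q$, we get
$$2g_{2Q}-2\le 2(2g_Q-2)+M^2/4.$$
By induction $2g_Q-2\le M^2/8$, which proves (c). ∎

*Proof for odd $\ell$.* Let $\mathrm{Ig}(Q)$ be the Igusa curve over a connected component of $X(4)_k$. We use the following facts from [KM, Ch. 12].

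- It is a smooth connected projective curve, Galois over $X(4)$ with group $(\mathbb Z/Q)^\times$.
- Its genus $g$ satisfies $2g-2+\#\{\text{cusps}\}=Q\,\phi(Q)\deg\underline\omega$, where $\underline\omega$ is the Hodge bundle on $X(4)$.
- Away from $\Sigma_0$ it classifies ordinary elliptic curves $E$ with a level 4 structure and an embedding $\iota:\mu_Q\hookrightarrow E$.

Let $K_Q$ be its function field, embedded in $k((q^{1/4}))$ by the Tate curve with its canonical $\mu_Q$. The group $\mathrm{SL}_2(\mathbb Z/4)\times(\mathbb Z/Q)^\times$ acts on $K_Q$ with fixed field $k(j)$. So $K_Q/k(j)$ is Galois and (c) holds.

Away from $\Sigma_0$, the embedding $\iota$ and the Weil pairing give an extension
$$0\to\mu_Q\to E[Q]\to\mathbb Z/Q\to0.$$
The fibre over $1$ is a $\mu_Q$-torsor. By Kummer theory it defines a class $\theta\in K_Q^\times/K_Q^{\times Q}$ satisfying (d).

For the Tate curve, with the appropriate sign for the pairing, this torsor consists of the $Q$-th roots of $q$ [KM, §8.8]. So $\theta\in q\,\mathbb K^Q$. The group $\mathrm{SL}_2(\mathbb Z/4)$ does not change the extension class, and replacing $\iota$ by $u\iota$ multiplies it by $u^{-2}$. This gives (a) and (b). ∎

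## 3. The norm estimate

Fix a curve field $F$ and an integer $\nu\ge0$. For large $Q$ put
$$L=FK_Q,\qquad \Gamma_Q=\chi(\operatorname{Gal}(L/F)).$$
The group $\Gamma_Q$ has index at most $[F\cap K_Q:k(j)]\le[F:k(j)]$ in the squares. Hence
$$|b\Gamma_Q|\gg_{F,\nu} Q\qquad\text{whenever }\ell^{\nu+1}\nmid b. \tag{3.1}$$

For $\varphi\in F$, Lemma 2.1(2) shows that the series $P_c\varphi$ with $c\in b\Gamma_Q$ are conjugate over $F$. In particular, if one of them is nonzero, they all are.

**Lemma 3.1.** *Let $\Sigma\supset\Sigma_0$ be a finite subset of the $j$-line. There are integers $d_v\ge0$, indexed by the places of $L$, with $\sum_v d_v\ll_{F,\Sigma}Q^3$, such that*
$$(-v(P_b\varphi))^+\le(-v(\varphi))^++d_v$$
*for every $b$ and every $\varphi\in F$ whose poles lie above $\Sigma$.*

*Proof.* We have $[L:F]\ll Q$ and $[L:K_Q]\ll1$. Castelnuovo's inequality [S, Thm. 3.11.3] gives
$$\operatorname{genus}(L)\le[L:F]\operatorname{genus}(F)+[L:K_Q]\operatorname{genus}(K_Q)+[L:F][L:K_Q]\ll Q^2.$$

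Let $S$ be the set of places of $L$ above $\Sigma$, so $|S|\ll Q$. The differential $\omega=d\theta/\theta$ has at most simple poles, and by (d) they lie in $S$. It therefore has $O(Q^2)$ zeros, counted with multiplicity.

Put $d_v=(Q-1)(1+v(\omega))$ if $v\in S$ or $v(\omega)>0$, and $d_v=0$ otherwise. Then $\sum d_v\ll Q^3$. At places of the first kind, the claim is Lemma 2.1(3).

At any other place we have $v(\varphi)\ge0$ and $v(\omega)=0$, so $v(P_b\varphi)>-Q$. But if $P_b\varphi\ne0$, its valuation is divisible by $Q$, by (d) and Lemma 2.1(1). Hence $v(P_b\varphi)\ge0$. ∎

Now suppose that $F/k(j)$ is Galois. For $\varphi\in F$, let $E(\varphi)$ be the set of negative exponents occurring in the conjugates of $\varphi$ over $k(j)$, and put
$$H(\varphi)=\sum_{e\in E(\varphi)}|e|.$$

**Proposition 3.2.** *Suppose $F/k(j)$ is Galois, and fix a nonzero $h\in k[j]$. Let $\varphi\in F$ be such that $h\varphi$ is integral over $k[j]$. If $\ell^{\nu+1}\nmid b$ and $P_b\varphi\neq0$, then*
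$$\sum_{c\in b\Gamma_Q}(\operatorname{ord}P_c\varphi)^+\ \ll\ Q^3+H(\varphi).$$
*The implied constant depends only on $F$, $h$ and $\nu$.*

*Proof.* Let $G=\operatorname{Gal}(L/k(j))$, and view $\chi$ as a character of $G$. By (b) and (c), its kernel has bounded order. The stabilizer of $b$ in $(\mathbb Z/Q)^\times$ has order at most $\ell^\nu$. So the map $\sigma\mapsto\chi(\sigma)b$ has fibres of bounded size.

Consider the norm
$$\Psi=\prod_{\sigma\in G}\sigma(P_b\varphi)=\prod_{\sigma\in G}P_{\chi(\sigma)b}(\sigma\varphi)\ \in k(j)^\times. \tag{3.2}$$
Its order of vanishing at $j=\infty$ is at most the number of its finite poles. Apply Lemma 3.1, with $\Sigma$ the union of $\Sigma_0$ and the zeros of $h$. This gives
$$\operatorname{ord}\Psi\le\sum_{v\nmid\infty}(-v(P_b\varphi))^+\le|G|\deg h+\sum_v d_v\ll Q^3 .$$

If the factor of (3.2) indexed by $\sigma$ has negative order $e$, then $e\in E(\varphi)$ and $e\equiv\chi(\sigma)b\bmod Q$. Each $e$ therefore arises from boundedly many $\sigma$. So the negative orders in (3.2) have total absolute value $O(H(\varphi))$.

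It follows that the positive orders have total $O(Q^3+H(\varphi))$. Every $P_c\varphi$ with $c\in b\Gamma_Q$ is among the factors. ∎

**Proof of Theorem 3.** Let $\varphi$ be the series and let $F=k(j,\varphi)$, which need not be Galois over $k(j)$. Fix a nonzero exponent $b$ occurring in $\varphi$. By Lemma 3.1, the norm
$$\Psi=\prod_{\sigma\in \operatorname{Gal}(L/F)}P_{\chi(\sigma)b}\,\varphi\in F^\times$$
has degree at most $[L:F]\deg\varphi+O(Q^3)$. So $\operatorname{ord}\Psi\le CQ^3$ for a constant $C$.

There are $O(Q)$ factors, each of order at least $\operatorname{ord}\varphi$. Hence $\sum_{c\in b\Gamma_Q}(\operatorname{ord}P_c\varphi)^+\ll Q^3$. By (3.1), $\gg Q$ residue classes contain a nonzero term with exponent $O(Q^2)$. Taking $Q\asymp\sqrt X$, with a small enough constant, proves the first assertion.

Now let $f$ be a $\lambda$-integral form of weight $w\in\frac12\mathbb Z$. The modular function $f^{24}/\Delta^{2w}$ satisfies a polynomial relation with $j$ over a number field. Scale the relation so that it is integral and nonzero modulo $\lambda$. Reducing it shows that $\bar f^{24}/\bar\Delta^{2w}$ is algebraic over $k(j)$.

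The series $\bar\Delta$ is algebraic too. For $\ell\le3$ it equals $1/j$. For $\ell\ge5$, the function $E_{\ell-1}^{12}/\Delta^{\ell-1}$ lies in $\mathbb Z_{(\ell)}[j]$, and $E_{\ell-1}\equiv1$. So $\bar f$ is algebraic over $k(j)$.

For the last assertion take $f=1/\eta(24z)$. ∎

## 4. Proofs of Theorems 1 and 2

Fix $N\ge3$ prime to $\ell$, and $w\in\mathbb Z$. Let $\mathcal M$ be the module of $\lambda$-integral weakly holomorphic forms of weight $w$ on $\Gamma(N)$. A bar denotes reduction modulo $\lambda$. We use three standard facts.

**(M1)** $\mathcal M$ is stable under $f\mapsto f|_w\gamma$ for $\gamma\in\mathrm{SL}_2(\mathbb Z)$. This is the $q$-expansion principle [K, §1.6].

**(M2)** All reductions $\bar f$ lie in one curve field $F$, Galois over $k(j)$, whose group is a quotient of $\mathrm{SL}_2(\mathbb Z/N)\times\mathbb F_\ell^\times$. The conjugates of $\bar f$ are exactly the series $u^w\,\overline{f|\gamma}$ with $u\in\mathbb F_\ell^\times$ and $\gamma\in\mathrm{SL}_2(\mathbb Z)$. There is a fixed nonzero $h\in k[j]$ such that every $h\bar f$ is integral over $k[j]$.

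Indeed, $F$ is the function field of $\mathrm{Ig}(\ell)$ over $X(N)$. The series $\bar f$ is the expansion of $f/\mathfrak a^w$, where $\mathfrak a$ is the canonical $(\ell-1)$-th root of the Hasse invariant. This weight one form has $q$-expansion 1 and vanishes only at the supersingular points. See [KM, Ch. 12] and [G, §5].

**(M3)** For a prime $m\equiv1\bmod \ell N$, the Hecke operator
$$T_m\sum_{e\in\frac1N\mathbb Z}a(e)q^e=\sum_{e\in\frac1N\mathbb Z}\big(a(me)+m^{w-1}a(e/m)\big)q^e$$
preserves $\mathcal M$ and commutes with $\mathrm{SL}_2(\mathbb Z)$. Here $a(e/m)=0$ unless $e/m\in\frac1N\mathbb Z$.

The commutation holds because $T_m$ is defined by the integer matrices of determinant $m$ that are $\equiv I\bmod N$. This set is stable under conjugation by $\mathrm{SL}_2(\mathbb Z)$.

**Proposition 4.1.** *Let $f\in\mathcal M$ and write $\bar f=\sum a(e)q^e$. Suppose that some $\overline{f|\gamma_0}$ has a nonzero term with exponent $e_0<0$. For each $\delta>0$ there is a constant $C$ such that the following holds for all large $Q$.*

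*Let $m,m'\in[Q^3,2Q^3]$ be distinct primes $\equiv1\bmod\ell N$. Then there is a square $s\in(\mathbb Z/Q)^\times$ with this property: for every subset $\mathcal B\subset sme_0\Gamma_Q$ with $|\mathcal B|\ge\delta Q$, at least $\delta Q/3$ exponents $e\in\frac1N\mathbb Z$ satisfy*
$$0<e\le CQ^2,\qquad e\bmod Q\in\mathcal B,\qquad a(me)\ne a(m'e).$$

*Proof.* Put $\varphi=\overline{T_mf-T_{m'}f}$. The forms $f|\gamma$ have only finitely many negative exponents in all.

For large $Q$, (M3) shows that the negative exponents of $\overline{(T_mf)|\gamma}$ are exactly $m$ times those of $\overline{f|\gamma}$. They are distinct from the corresponding exponents for $m'$. By (M2), $E(\varphi)$ thus has $O(1)$ elements, each of size $O(Q^3)$. Hence
$$H(\varphi)\ll Q^3.$$

Some conjugate $\sigma\varphi$ has a nonzero term with exponent $me_0$. Extend $\sigma$ to $L$ and put $b=\chi(\sigma)^{-1}me_0$. Then $P_b\varphi\ne0$, by Lemma 2.1(2).

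Apply Proposition 3.2, with $\nu$ the $\ell$-adic valuation of $e_0$. It gives
$$\sum_{c\in b\Gamma_Q}(\operatorname{ord}P_c\varphi)^+\le C_0Q^3,$$
with $C_0$ independent of $Q$, $m$ and $m'$.

So at least $\delta Q/2$ classes $c\in\mathcal B$ have $\operatorname{ord}P_c\varphi\le2C_0Q^2/\delta$. Only $O(1)$ of these orders are $\le0$. If $e$ is one of the positive ones, then $0<Ne<\min(m,m')$. The nonzero coefficient of $q^e$ in $\varphi$ is therefore $a(me)-a(m'e)$. ∎

**Proof of Theorem 2.** We may assume $N\ge3$. By (3.1), Proposition 4.1 applies with $\mathcal B$ the whole orbit and a fixed $\delta>0$.

By the prime number theorem in progressions, the primes $\equiv1\bmod\ell N$ in $[Q^3,2Q^3]$ contain $\gg Q^3/\log Q$ disjoint pairs $\{m,m'\}$. Each pair gives $\gg Q$ exponents $e$. These exponents are integers, because $f$ has integral exponents and $m\equiv m'\equiv1 \bmod N$. For each $e$, at least one of $a(me)$ and $a(m'e)$ is different from $c$ modulo $\lambda$.

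The number $me$ determines $m$ and $e$, since $m$ is the largest prime factor of $Nme$. We have therefore found $\gg Q^4/\log Q$ distinct indices, all at most $2CQ^5$. Take $Q$ to be the largest power of $\ell$ with $2CQ^5\le X$. ∎

**Proof of Theorem 1.** Take $\ell=2$, and let $J=j^{1/3}=E_4/\eta^8$. This function transforms under $\mathrm{SL}_2(\mathbb Z)$ by a cubic character that is trivial on $\Gamma(3)$, and $J(-1/z)=J(z)$. Since $E_4\equiv1$ and $\eta(z)^8\equiv\eta(8z)$ modulo 2,
$$\bar J=\sum_{n\ge0}p(n)\,q^{8n-1/3}.$$

Write $t=2^\alpha t_0$ with $t_0$ odd, and define
$$f(z)=\sum_{\beta=0}^{t_0-1}\exp\!\Big(-2\pi i\,\frac{\beta(8r-1/3)}{t_0}\Big)\,J\Big(z+\frac\beta{t_0}\Big).$$
This is a weakly holomorphic form of weight 0 on $\Gamma(N)$, where $N=3t_0^2$. It has integer coefficients, and
$$\bar f=\sum_{n\equiv r\ (t_0)}p(n)\,q^{8n-1/3}=:\sum a(e)q^e.$$

*A pole.* In $f(-1/z)$, the term $\beta=0$ is $J(z)=q^{-1/3}+\cdots$. For $\beta\ne0$, put $d=\gcd(\beta,t_0)<t_0$. Then
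$$\begin{pmatrix}\beta&-t_0\\ t_0&0\end{pmatrix}\in\mathrm{SL}_2(\mathbb Z)\begin{pmatrix}d&*\\0&t_0^2/d\end{pmatrix},$$
so the corresponding term has order $-d^2/(3t_0^2)>-1/3$. Thus $f(-1/z)$ begins with $q^{-1/3}$, and Proposition 4.1 applies with $e_0=-1/3$.

*The orbit.* The group $\mathrm{SL}_2(\mathbb Z/N)$ is generated by unipotent matrices of odd order, while $\operatorname{Gal}(K_Q/k(j))$ is a 2-group. Hence $F\cap K_Q=k(j)$. So $\Gamma_Q$ consists of all classes $\equiv1\bmod8$.

Use primes $m,m'\equiv1\bmod24t^2$. The orbit in Proposition 4.1 then consists of all classes $\equiv-1/3\bmod8$. We may therefore take
$$\mathcal B=\{c\in\mathbb Z/Q:\ c\equiv8r-1/3\bmod2^{\alpha+3}\},\qquad\delta=2^{-\alpha-3}.$$

*Counting.* Let $e$ be an exponent supplied by the proposition. One of $a(me)$ and $a(m'e)$ is nonzero, so $3e$ is an integer $\equiv24r-1\bmod24t_0$. By the choice of $\mathcal B$, this congruence holds modulo $24t$. Hence
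$$3me=24n-1,\qquad3m'e=24n'-1,\qquad n\equiv n'\equiv r\bmod t.$$
Since $a(me)\ne a(m'e)$, the numbers $p(n)$ and $p(n')$ have opposite parity.

As in the proof of Theorem 2, disjoint pairs of primes give $\gg Q^4/\log Q$ disjoint pairs $\{n,n'\}$, all of size $O(Q^5)$. Each pair contains one value of each parity. Taking $Q\asymp X^{1/5}$, with a small enough constant, completes the proof. ∎

*Remark.* For $t=1$ the proof needs no theory of modular curves in characteristic 2. Take $F=k(\bar J)$, which is cyclic of degree 3 over $k(j)$. By Lemma 5.1 below, $\varphi\in\bar J\,k[j]$. So we may take $h=1$, and the conjugates of $\varphi$ are its multiples by cube roots of unity.

## 5. Proof of Theorem 4

Keep $\ell=2$. Put $x=q^{1/3}$ and write $J=\sum C(n)x^n$.

**Lemma 5.1.** *For each positive $m\equiv1\bmod6$, the series*
$$J_m=x^{-m}+\sum_{n\ge1}\Big(\sum_{a\mid(m,n)}\frac ma\,C(mn/a^2)\Big)x^n$$
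*lies in $J\cdot\mathbb Z[j]$.*

*Proof.* This is classical. The series is the expansion of
$$\sum_{ad=m}\ \sum_{b\bmod d}J\big((az+3b)/d\big).$$
Up to sign, the matrices in this sum represent the $\Gamma(3)$-orbits on integer matrices of determinant $m$ that are $\equiv I\bmod3$. As in (M3), $J_m$ transforms under $\mathrm{SL}_2(\mathbb Z)$ by the same character as $J$.

So $J_m=J\rho(j)$ for a rational function $\rho$. Since $J_m^3=j\rho(j)^3$ is holomorphic on the upper half plane, $\rho$ is a polynomial. The expansion shows that its coefficients are integers. ∎

Let $\mathcal A=\{24n-1:p(n)\text{ odd}\}$, so that $\bar J=\sum_{a\in\mathcal A}x^a$. Put $A(X)=|\mathcal A\cap[1,X]|$. Suppose that
$$A(X)\ll X^\alpha\quad\text{for some }\alpha\in(3/4,1).$$
It suffices to prove that $\alpha\ge(1+\sqrt5)/4$.

**Step 1: an identity.** Put $R=Q^2$. For a pair $\mathbf s=(s_1,s_2)$ of positive odd integers, let
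$$\|\mathbf s\|=s_1^2+2s_2^2,\qquad\kappa(\mathbf s)=s_1^2/s_2^2\in\mathbb Z/Q.$$
For $\kappa\equiv1\bmod8$, consider the binary theta series
$$\psi_\kappa=\sum_{\kappa(\mathbf s)=\kappa}q^{\|\mathbf s\|}=\sum_{b\in\mathbb Z/Q,\ b\equiv1\,(8)}P_{\kappa b}\Delta\cdot(P_b\Delta)^2 .$$
Series of this kind appear in [NS].

The series $\psi_\kappa$ is fixed by $\operatorname{Gal}(K_Q/k(\Delta))$ and is integral over $k[\Delta]$. It is therefore a polynomial in $\Delta$. By (2.2), its degree is at most $Q^2/16$.

Since $\Delta=\bar J^{-3}$ and $R\equiv1\bmod3$, it follows that
$$\Omega_\kappa:=\bar J^{R}\psi_\kappa=\sum_{a\in\mathcal A}\ \sum_{\kappa(\mathbf s)=\kappa}x^{Ra+3\|\mathbf s\|}$$
lies in $\bar J\,k[j]$. An element of $\bar J\,k[j]$ is determined by its principal part, and negative exponents arise here only from $a=-1$. Lemma 5.1 now gives
$$\Omega_\kappa=\sum_{\kappa(\mathbf s)=\kappa,\ 3\|\mathbf s\|<R}\bar J_{R-3\|\mathbf s\|}. \tag{5.1}$$

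**Step 2: the series $\Omega_\kappa$ have many terms.** Since $A(X)=o(X)$, there are arbitrarily large $Y$ with $A(2Y)\le2A(Y)$. For such a $Y$, let $Q$ be the least power of 2 with $Q\ge A(Y)\log^2Y$.

Consider the pairs $(a,\mathbf s)$ with $a\in\mathcal A$ and
$$0<n:=Ra+3\|\mathbf s\|\le2RY.$$
There are $\gg A(Y)Q^2Y$ of them, and all satisfy $a\le2Y$ and $s_1,s_2\ll Q\sqrt Y$. Call two distinct pairs a *collision* if they have the same $\kappa$ and the same $n$.

In a collision, $\|\mathbf s\|\equiv\|\mathbf s'\|\bmod Q$, so $(\kappa+2)s_2^2\equiv(\kappa+2)s_2'^2$. Hence $s_i'^2\equiv s_i^2\bmod Q$ for $i=1,2$. We can therefore write
$$\pm s_i'=s_i+u_iQ/2,\qquad |u_i|\ll\sqrt Y,\qquad(u_1,u_2)\ne(0,0).$$

Given $a,a',u_1,u_2$, the equation $n=n'$ fixes the value of $u_1s_1+2u_2s_2$. The number of possible $\mathbf s$ is then
$$\ll1+\frac{Q\sqrt Y\,\gcd(u_1,u_2)}{\max(|u_1|,|u_2|)} .$$
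The sum of this over $(u_1,u_2)$ is $\ll QY\log Y$. So the number of collisions is
$$\ll A(Y)^2\,QY\log Y\ll A(Y)Q^2Y/\log Y.$$

Most pairs thus take part in no collision. Hence there are $\gg A(Y)Q^2Y\gg Q^3Y/\log^2Y$ pairs $(\kappa,n)$ with $0<n\le2RY$ for which $x^n$ occurs in $\Omega_\kappa$.

**Step 3: comparison.** By (5.1), for each such $(\kappa,n)$ there is an $\mathbf s$ with $\kappa(\mathbf s)=\kappa$ such that $x^n$ occurs in $\bar J_m$, where $m=R-3\|\mathbf s\|$. By the divisor bound, each $m$ arises from $O_\varepsilon(Q^\varepsilon)$ choices of $\mathbf s$.

By Lemma 5.1, if $x^n$ occurs in $\bar J_m$, then $mn/d^2\in\mathcal A$ for some $d\mid(m,n)$. Writing $\tau$ for the divisor function, the number of such pairs $(m,n)$ is at most
$$\sum_{d\ge1}\ \sum_{a\in\mathcal A,\ 0<a\le2R^2Y/d^2}\tau(a)\ \ll_\varepsilon(Q^4Y)^{\alpha+\varepsilon}.$$

So for every $\beta>\alpha$ we have $Q^3Y\ll(Q^4Y)^\beta$. Also $Q\ll Y^\beta$. Therefore
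$$Y^{1-\beta}\ll Q^{4\beta-3}\ll Y^{\beta(4\beta-3)}.$$
Since $Y$ can be arbitrarily large, $4\beta^2-2\beta-1\ge0$. Letting $\beta\to\alpha$ gives $\alpha\ge(1+\sqrt5)/4$. ∎
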